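# Rado's and Roth's theorems for forms in many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which nonsingular integral forms in sufficiently many variables are partition regular. The answer is a local–global principle, with one explicit condition over $\mathbb R$ and one over each $\mathbb Q_p$. We also determine which of these forms have non-trivial zeros in every dense set of integers, or in every dense set of primes. Such criteria were previously known for diagonal forms. For non-diagonal forms of degree $d$, it suffices that the singular locus have codimension at least $d^2 4^{d+2}$, and we obtain the correct order of magnitude for the number of solutions. The results extend to systems with no diagonal linear combination.

## 1. Introduction

### Previous results

An equation is *partition regular* if every finite colouring of $\mathbb N$ admits a monochromatic solution. Rado [Ra] proved that $\sum c_ix_i=0$, with all $c_i\ne0$, is partition regular exactly when some nonempty set of coefficients sums to zero. For at least three variables, the equation has non-trivial solutions in every dense set exactly when $\sum c_i=0$. This goes back to Roth [Ro] for the integers and to Green [G1] for the primes. Finding such criteria for nonlinear equations is a long-standing problem; see the introduction of [CLP].

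For forms of higher degree, the known criteria concern diagonal equations.

- Browning and Prendiville [BP] and Chow [Ch] proved Roth-type theorems for $\sum c_ix_i^d=0$.
- Chow, Lindqvist and Prendiville [CLP] proved that Rado's criterion characterises partition regularity of this equation in at least $(1+o(1))d\log d$ variables.
- There are extensions to diagonal systems [Cha], to equations $\sum c_iP(x_i)=b$ [CC], and to a diagonal equation paired with a linear one [CPV].

Much less was known for non-diagonal forms. There are necessary conditions for partition regularity, and sufficient conditions for special families [DL, BLM]. Translation-invariant forms can be treated by Szemerédi's theorem, as noted in [CM]. For translation-invariant quadratic forms there are quantitative density theorems, including in the primes [Ke, Zh, PTZZ]. General forms in many variables have been solved in the full set of primes [CM, Y, LZ, DY], but those theorems do not apply to arbitrary dense subsets or colourings. To my knowledge, no Rado or Roth criterion for general nonsingular forms was known in any degree $d\ge2$, however large the number of variables.

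### New results

The *rank* $\operatorname{rk}f$ of a form $f$ is the codimension of its affine singular locus $\{\nabla f=0\}$ over $\mathbb C$. Let $F=(F_1,\dots,F_R)$ be integral forms of degree $d\ge2$ in $n$ variables, and put
$$\operatorname{rk}F=\min_{\lambda\in\mathbb C^R\setminus\{0\}}\operatorname{rk}(\lambda\cdot F).$$
A zero of $F$ is *nonsingular* if the Jacobian has rank $R$ there. Our hypothesis is:

**(H)** No form $\lambda\cdot F$ with $\lambda\ne0$ is diagonal, and $\operatorname{rk}F\ge\rho_0(d,R)$.

Here $\rho_0(d,1)=d^24^{d+2}$, and $\rho_0(d,R)$ for $R\ge2$ is defined in §3. Write $\|\cdot\|$ for the distance to the nearest integer, $[N]=\{1,\dots,N\}$, and $\mathbb Q_\infty=\mathbb R$. Consider the following local conditions.

**(L$_p$)** For every $k\ge1$, $F$ has a nonsingular zero whose coordinates are all nonzero $k$-th powers in $\mathbb Q_p$.

**(L$_\infty$)** For every $\varepsilon>0$, $F$ has a nonsingular zero $x\in\mathbb R_{>0}^n$ with $\|\log_2x_i\|<\varepsilon$ and $\|\log_3x_i\|<\varepsilon$ for all $i$.

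**Theorem 1.** *Assume (H). The following are equivalent.*

(a) *Every finite colouring of $\mathbb N$ admits a monochromatic nonsingular zero of $F$.*

(b) *For every $r$ and all large $N$, every $r$-colouring of $[N]$ admits $\gg_{F,r}N^{n-Rd}$ monochromatic nonsingular zeros with distinct coordinates.*

(c) *Condition (L$_v$) holds at every place $v$ of $\mathbb Q$.*

**Theorem 2.** *Assume (H). Let $\mathcal U_N$ denote either $[N]$ or the set of primes in $[N]$. In each case the following are equivalent.*

(a) *For every $\delta>0$ and all large $N$, if $A\subseteq\mathcal U_N$ and $|A|\ge\delta|\mathcal U_N|$, then $A^n$ contains a nonsingular zero of $F$.*

(b) *For every $\delta>0$ and all large $N$, every such $A^n$ contains $\gg_{F,\delta}|\mathcal U_N|^nN^{-Rd}$ nonsingular zeros with distinct coordinates.*

(c) *For every place $v$, the point $\mathbf 1=(1,\dots,1)$ is in the closure of the set of nonsingular zeros of $F$ in $\mathbb Q_v^n$.*

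Let $\mathbf 1_I$ be the indicator vector of $I\subseteq[n]$.

**Corollary 3.** *Let $F$ be a nonsingular form of degree $d\ge2$ in $n$ variables, with $n$ sufficiently large in terms of $d$. For non-diagonal $F$, it suffices that $n\ge d^24^{d+2}$.*

(i) *The equation $F=0$ is partition regular if and only if (L$_v$) holds for every $v$.*

(ii) *Suppose that the restriction of $F$ to every coordinate subspace is nonsingular. Then $F=0$ is partition regular if and only if $F(\mathbf 1_I)=0$ for some nonempty $I$.*

(iii) *Suppose that $F$ is non-diagonal. Every set of positive upper density in $\mathbb N$ contains a solution with distinct coordinates if and only if $F(\mathbf 1)=0$. The same holds for sets of positive relative upper density in the primes.*

For example, let $s\ge d^24^{d+2}$. By Theorem 2, the equation $x_1^d+\dots+x_s^d=s\,y_1\cdots y_d$ has solutions in distinct elements of any dense set of primes.

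The subset-sum criterion in (ii) fails for general nonsingular forms, even for quadratic ones. An example is given in §7.

The implied constants in the theorems come from compactness and are not explicit. Systems with $R\ge2$ that have a diagonal linear combination are not treated.

### Method

The starting point is Yamagishi's structural dichotomy [Y]. Split the variables into two blocks. If the part of $F$ involving both blocks has large rank, then two applications of Cauchy–Schwarz remove all weights from the exponential sum. Otherwise, by subadditivity, the rank is carried by the pure parts.

Yamagishi treats the second case by Vaughan's identity, which is unavailable for an arbitrary set. We use Bessel's inequality instead, in a mean value argument modelled on that of Liu and Zhao [LZ]. We find that a single non-diagonal monomial is enough to give a minor arc bound for arbitrary weights, with no logarithmic loss. For generic quadratic forms, bounds of this kind appear in [G2, PTZZ].

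This bound reduces both theorems to questions about measurable subsets of $\mathbb R_{>0}\times\prod_{p\le W}\mathbb Q_p^\times$. We answer the colouring question by combining quantifier elimination with topological multiple recurrence.

Implied constants may depend on $F$ and on an arbitrarily small $\varepsilon>0$. We write $e(t)=e^{2\pi it}$ and
$$D=(d-1)2^{d-1}.$$

## 2. Rank, height and Weyl's inequality

Singular loci are cones, so the codimension of the intersection of two of them is at most the sum of their codimensions. Hence, for forms of degree $d$,
$$\operatorname{rk}(f+g)\le\operatorname{rk}f+\operatorname{rk}g.\tag{2.1}$$
A form with a linear factor has rank at most 2. Therefore restriction to a hyperplane lowers the rank of a form, or of a system, by at most 2. Compare [Y, Lemmas 3.1 and 3.2].

For $\gamma\in\mathbb T^s=(\mathbb R/\mathbb Z)^s$, use the supremum norm and define the *height*
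$$H(\gamma)=\min_{q\in\mathbb N}\max\big(q,\,N^d\|q\gamma\|\big).$$
Dirichlet's theorem gives $H(\gamma)\ll N^{sd/(s+1)}$. Also $H(\gamma-\gamma')\le2H(\gamma)H(\gamma')$.

Give $\mathbb T^R$ the measure $d\mu=N^{Rd}d\alpha$. For $X\ge1$ and $K>R+1$ we have
$$\mu\{H\le X\}\ll X^{R+1},\qquad\int_{H>X}H^{-K}d\mu\ll X^{R+1-K}.\tag{2.2}$$

We need Birch's estimate [Bi], in the form due to Dietmann [Di] and Schindler [Sc], but without the factor $N^\varepsilon$.

**Lemma 4.** *Let $f=(f_1,\dots,f_s)$ be integral forms of degree $d$ in $m$ variables, and let $0<\kappa<\operatorname{rk}f/(sD)$. If $P$ is a real polynomial of degree at most $d$ whose degree $d$ part is $\gamma\cdot f$, then*
$$\Big|N^{-m}\sum_{x\in[N]^m}e(P(x))\Big|\ll_{f,\kappa}H(\gamma)^{-\kappa}.$$

*Proof.* Let $\Theta$ be the left side, and put $\rho=\operatorname{rk}f$ and $H=H(\gamma)$. For $h=(h_1,\dots,h_{d-1})\in(\mathbb Z^m)^{d-1}$ put
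$$\Psi_j(h)=\partial_{h_1}\cdots\partial_{h_{d-1}}\partial_jf\in\mathbb Z^s.$$
Weyl differencing [Bi, Lemma 2.1] gives
$$\Theta^{2^{d-1}}\ll N^{-(d-1)m}\sum_{|h|<N}\prod_{j=1}^m\min\Big(1,\frac1{N\|\gamma\cdot\Psi_j(h)\|}\Big).$$
Let $\mathcal N(X)$ count the $h$ with $|h|<X$ and $\|\gamma\cdot\Psi_j(h)\|<X^{d-1}N^{-d}$ for all $j$.

Terms with some $\|\gamma\cdot\Psi_j(h)\|>H^\rho/N$ contribute $O(H^{-\rho})$. For the other terms, fix $h_1,\dots,h_{d-2}$ and sort the vectors $(\gamma\cdot\Psi_j(h))_j \bmod 1$ into half-open cubes of side $1/N$. If two values of $h_{d-1}$ lie in the same orthant and give the same cube, their difference gives a tuple counted by $\mathcal N(N)$. Summing over the cubes yields
$$\Theta^{2^{d-1}}\ll H^{-\rho}+(\log2H)^mN^{-(d-1)m}\mathcal N(N).$$
Davenport's shrinking lemma [Da, Lemma 12.6], applied $d-1$ times, gives
$$\mathcal N(N)\ll(N/X)^{(d-1)m}\mathcal N(X)\qquad(1\le X\le N).$$
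Take $X=cH^{1/(s(d-1))}$ with $c>0$ small. Then $X\le N$. We may assume $X\ge1$, since otherwise $H\ll1$.

Suppose that the vectors $\Psi_j(h)$, with $h$ counted by $\mathcal N(X)$, span $\mathbb Q^s$. Let $q$ be the absolute value of the determinant of $s$ independent ones. Cramer's rule gives $\max(q,N^d\|q\gamma\|)\ll X^{s(d-1)}$. For small $c$ this contradicts the definition of $H$.

So there is $\lambda\ne0$ such that all these $h$ lie on the cone $\{\lambda\cdot\Psi_j(h)=0\text{ for all }j\}$. This cone meets the diagonal $h_1=\dots=h_{d-1}$ in the singular locus of $\lambda\cdot f$, so it has codimension at least $\rho$. Its degree is bounded independently of $\lambda$. Thus $\mathcal N(X)\ll X^{(d-1)m-\rho}$, and the lemma follows. ∎

**Lemma 5.** *Under (H), the number of zeros of $F$ in $[N]^n$ that are singular or have two equal coordinates is $O(N^{n-Rd-1})$.*

*Proof.* Our values of $\rho_0$ exceed $(R+1)RD+2$. The locus where the Jacobian has rank less than $R$ therefore has dimension at most $n-\operatorname{rk}F+R-1\le n-Rd-1$.

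The restriction of $F$ to $x_i=x_j$ has rank greater than $(R+1)RD$. By orthogonality, Lemma 4 and (2.2), it has $O(N^{n-1-Rd})$ zeros in $[N]^{n-1}$. ∎

## 3. Minor arcs with arbitrary weights

We treat two cases together. In the *integer case*, $\mathbb E$ is the uniform average over $[N]$ in each variable. In the *prime case*, each variable runs over the primes $p\le N$, with probability proportional to $\log p$.

For functions $b_i:[N]\to\mathbb C$ with $|b_i|\le1$, put
$$S(\alpha)=\mathbb E_x\,b_1(x_1)\cdots b_n(x_n)\,e(\alpha\cdot F(x)).$$
For a block $y$ of variables, $b(y)$ denotes the product of the corresponding weights.

**Proposition 6.** *Assume (H). There is $\eta>0$ such that, in both cases,*
$$\int_{H(\alpha)>Q}|S(\alpha)|\,d\mu\ll Q^{-\eta},$$
*uniformly in $N\ge2$, $Q\ge1$ and the $b_i$.*

By dyadic summation it suffices to bound
$$T=\int_{\mathfrak m}|S|\,d\mu,\qquad\mathfrak m=\{Q<H\le2Q\}.$$
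A prime-weighted sum is $O((\log N)^n)$ times a sum from the integer case. So the integer case implies the prime case, with $\eta/2$ in place of $\eta$, whenever $Q>(\log N)^{2n/\eta}$. In the prime case we may therefore assume that $Q$ is at most a fixed power of $\log N$. The following argument then covers both cases.

### Step 1: two basic estimates

Let $P$ be a sum of at most four terms $\pm\alpha\cdot F(\cdots)$, with possibly different $\alpha\in\mathfrak m$. Suppose each argument of $F$ is a summation variable or a fixed element of $[N]$. Suppose also that the degree $d$ part of $P$ is $\gamma\cdot f$, where $H(\gamma)\ll Q^2$. With $\kappa$ as in Lemma 4, we claim that
$$|\mathbb E\,e(P)|\ll Q^\varepsilon H(\gamma)^{-\kappa}.\tag{3.1}$$

In the integer case this is Lemma 4. In the prime case, $e(P)$ is the product of a function periodic modulo some $q\le(2Q)^4$ and a smooth function with first derivatives $O(Q/N)$. By the Siegel–Walfisz theorem and partial summation, we may replace the prime average in each variable by the uniform average with weight
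$$\frac q{\phi(q)}1_{(x,q)=1}=\prod_{p\mid q}\Big(1-\frac1{p-1}\sum_{a=1}^{p-1}e(ax/p)\Big).$$
The error is $O_B((\log N)^{-B})$ for every $B$, which is acceptable. The new weight is a combination of linear phases whose coefficients have absolute sum at most $2^{\omega(q)}\ll Q^\varepsilon$. Linear phases do not change the degree $d$ part, so Lemma 4 gives (3.1).

Next let $P(t,u)$ be a single such term, with its summation variables split into blocks $t,u$. As in [Y, §4], two applications of Cauchy–Schwarz give
$$|\mathbb E_{t,u}b(t)b(u)e(P)|^4\le\mathbb E_{t,t',u,u'}\,e\big(P(t,u)-P(t',u)-P(t,u')+P(t',u')\big).$$
For fixed $t',u'$, the degree $d$ part of the new phase consists of the degree $d$ monomials of $P$ that involve both blocks. If this *mixed part* is $\gamma\cdot f$, with $H(\gamma)\ll Q^2$, then (3.1) gives
$$|\mathbb E_{t,u}b(t)b(u)e(P)|\ll Q^\varepsilon H(\gamma)^{-\kappa/4}.\tag{3.2}$$

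### Step 2: a small saving from non-diagonality

We shall partition the variables as $x=(y,z,w)$. Put
$$\varphi_\alpha(y,z)=\mathbb E_w\,b(w)e(\alpha\cdot F(y,z,w)).$$
We first choose $w$, with at most $Rd$ variables, so that for some $\sigma=\sigma(d,R)>0$,
$$|\varphi_\alpha(y,z)|\ll Q^{-\sigma}\qquad\text{for all }\alpha\in\mathfrak m\text{ and all }y,z.\tag{3.3}$$

If $R=1$, let $w$ consist of the variables of one non-diagonal monomial of $F$. Split $w$ into one variable and the rest. The mixed part is $\alpha f$ with $f\ne0$, so $\operatorname{rk}f\ge1$. Thus (3.2) gives (3.3) with $\sigma=1/(5D)$.

If $R\ge2$, then (H) provides $R$ non-diagonal monomials whose coefficient vectors $c_1,\dots,c_R\in\mathbb Z^R$ are linearly independent. Let $w$ consist of their variables. Cramer's rule gives $H(\alpha)\ll\prod_jH(c_j\cdot\alpha)$, so $H(c_j\cdot\alpha)\gg Q^{1/R}$ for some $j$. Split $w$ into one variable of the $j$-th monomial and the rest.

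Let $f$ list all monomials of degree $d$ in $w$ that involve both blocks. They are linearly independent, so $\operatorname{rk}f\ge1$. The mixed part is $\gamma\cdot f$, where the entries of $\gamma$ are integral linear forms in $\alpha$ and one entry is $c_j\cdot\alpha$. Hence $Q^{1/R}\ll H(\gamma)\ll Q$, and (3.3) again follows from (3.2).

### Step 3: reduction to a mean square

Put $X=Q^{\sigma/(2R+2)}$. Choose an integer $K=K(d,R)>R+1$ as follows, writing $\Delta=Q^{R+1}X^{R+1-K}$.

- If $R=1$, take $K=40D+4$. Then $\Delta=Q^{-\sigma/2}$.
- If $R\ge2$, take $K$ so large that $\Delta\le Q^{-3\sigma}$.

Suppose that vectors $\psi_\alpha$ in an inner product space satisfy $|\langle\psi_\alpha,\psi_{\alpha'}\rangle|\ll Q^\varepsilon H(\alpha-\alpha')^{-K}$ for $\alpha,\alpha'\in\mathfrak m$. Then
$$\Big\|\int_{\mathfrak m}\psi_\alpha\,d\mu\Big\|_2^2\ll Q^{\sigma/2}\int_{\mathfrak m}\|\psi_\alpha\|_2^2\,d\mu+Q^\varepsilon\Delta.\tag{3.4}$$
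To see this, expand the square. When $H(\alpha-\alpha')\le X$, use $2|\langle\psi_\alpha,\psi_{\alpha'}\rangle|\le\|\psi_\alpha\|_2^2+\|\psi_{\alpha'}\|_2^2$. Otherwise use the assumed decay. Then apply (2.2).

Put
$$F_y=F(y,0,0),\qquad B_\alpha(y)=\mathbb E_z\,b(z)\varphi_\alpha(y,z),\qquad J=\int_{\mathfrak m}\mathbb E_y|B_\alpha(y)|^2\,d\mu.$$
We shall arrange that
$$\operatorname{rk}F_y>KRD.\tag{3.5}$$
Expand $\mathbb E_yB_\alpha\overline{B_{\alpha'}}$ and fix all variables except $y$. The average over $y$ carries no weight $b$, and its phase has degree $d$ part $(\alpha-\alpha')\cdot F_y$. By (3.1) it is $O(Q^\varepsilon H(\alpha-\alpha')^{-K})$.

Choose $\xi(\alpha)$ of modulus 1 with $\xi S=|S|$. Then $T=\mathbb E_yb(y)\int_{\mathfrak m}\xi(\alpha)B_\alpha(y)\,d\mu$. Cauchy–Schwarz and (3.4) give
$$T^2\ll Q^{\sigma/2}J+Q^{-\sigma/2+\varepsilon}.$$
It is therefore enough to prove
$$J\ll Q^{-\sigma+\varepsilon}.\tag{3.6}$$

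### Step 4: the dichotomy for one form

Let $R=1$, so that $\operatorname{rk}F\ge64D^2$. Setting $w=0$ lowers the rank by at most $2d\le2D$. Order the remaining variables, and let $y$ be the shortest initial segment with $\operatorname{rk}F_y>KD$. Then (3.5) holds and $\operatorname{rk}F_y\le KD+2$.

Let $z$ be the other variables, and write
$$F(y,z,0)=F_y+F_{yz}+F_z,$$
where $F_{yz}$ is the mixed part. By (2.1),
$$\operatorname{rk}F_{yz}+\operatorname{rk}F_z\ge64D^2-2D-(KD+2)>16D.$$
So one of the following two cases occurs.

*Case I: $\operatorname{rk}F_{yz}>12D$.* Fix $w$ and apply (3.2) to the blocks $y,z$, with $\kappa=12$. This gives $S(\alpha)\ll Q^{-3+\varepsilon}$ on $\mathfrak m$. Hence $T\ll Q^{-1+\varepsilon}$ directly.

*Case II: $\operatorname{rk}F_z>4D$.* Fix $y$. By (3.3), and by (3.1) applied to the variables $z$,
$$\big|\mathbb E_z\varphi_\alpha(y,z)\overline{\varphi_{\alpha'}(y,z)}\big|\ll Q^\varepsilon\min\big(Q^{-2\sigma},H(\alpha-\alpha')^{-4}\big).$$
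Integrate over $\alpha'\in\mathfrak m$, splitting at $H(\alpha-\alpha')=Q^{\sigma/2}$. By (2.2) the result is $O(Q^{-\sigma+\varepsilon})$. Schur's test for this Gram kernel gives the Bessel inequality
$$\int_{\mathfrak m}|B_\alpha(y)|^2d\mu\le\mathbb E_z|b(z)|^2\cdot\sup_{\alpha\in\mathfrak m}\int_{\mathfrak m}\big|\mathbb E_z\varphi_\alpha\overline{\varphi_{\alpha'}}\big|\,d\mu(\alpha')\ll Q^{-\sigma+\varepsilon}.$$
Averaging over $y$ proves (3.6).

### Step 5: systems

Let $R\ge2$. Put $k=KRD$ and
$$\rho_0(d,R)=2Rd+2d^{k+R}+k+R.$$
Let $F'=F|_{w=0}$, a system in $n'$ variables. For a set $z$ of these variables, let $V_z\subseteq\mathbb C^R\times\mathbb C^{n'}$ be defined by the equations $\lambda\cdot\partial_iF'(x)=0$ for $x_i\in z$. We consider only the components of $V_z$ not contained in $\{\lambda=0\}$.

Suppose these components all have codimension at least $j$, where $j<k+R$. By Bézout's theorem, at most $d^j$ of them have codimension exactly $j$. The set $\{(\lambda,x):\lambda\ne0,\ \nabla(\lambda\cdot F')(x)=0\}$ has codimension at least $\operatorname{rk}F'>j$. So on each component of codimension $j$, some $\lambda\cdot\partial_iF'$ does not vanish identically. Adding the corresponding variables $x_i$ to $z$ makes all codimensions at least $j+1$.

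Starting from $z=\emptyset$, we reach codimension at least $k+R$ with $|z|\le d^{k+R}$. The equations are homogeneous in $\lambda$, so every fibre of $V_z$ over $\lambda\ne0$ has codimension greater than $k$ in $\mathbb C^{n'}$.

Let $y$ be the remaining variables. The systems $F'-F_y$ and $F'$ have the same derivatives in the variables $z$, so $\operatorname{rk}(F'-F_y)>k$. Also $\operatorname{rk}F_y\ge\operatorname{rk}F-2Rd-2|z|>k$, which is (3.5).

Now put $\psi_\alpha(y,z)=\varphi_\alpha(y,z)\overline{B_\alpha(y)}$. Then $J=\mathbb E_{y,z}b(z)\int_{\mathfrak m}\psi_\alpha\,d\mu$. Expanding $\mathbb E_{y,z}\psi_\alpha\overline{\psi_{\alpha'}}$ gives four-term phases whose degree $d$ part in $(y,z)$ is $(\alpha-\alpha')\cdot(F'-F_y)$. So (3.1) allows us to apply (3.4). With (3.3), this gives
$$J^2\ll Q^{\sigma/2}Q^{-2\sigma}J+Q^{-3\sigma+\varepsilon}.$$
Hence (3.6) holds, and Proposition 6 is proved. ∎

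## 4. Reduction to finitely many places

Assume (H) throughout this section.

### Limits of weights

Let $\mathbb K=[0,1]\times\widehat{\mathbb Z}$, with points $z=(z_\infty,z_{\rm f})$. Let $m$ be Lebesgue measure times Haar probability measure on $\widehat{\mathbb Z}$ in the integer case, or on $\widehat{\mathbb Z}^\times$ in the prime case. For continuous $\phi$ on $\mathbb K$ we have $\mathbb E_x\phi(x/N,x)\to\int\phi\,dm$. In the prime case this is the prime number theorem in progressions.

Say that weights $b^{(N)}:[N]\to[0,1]$ *converge to* $g$, along a sequence of $N$, if
$$\mathbb E_xb^{(N)}(x)\phi(x/N,x)\to\int g\phi\,dm$$
for all continuous $\phi$. By weak compactness of measures, every sequence of weights has a subsequence converging to a measurable $g:\mathbb K\to[0,1]$.

Give $\Xi=(\mathbb Q/\mathbb Z)^R\times\mathbb R^R$ the product of counting and Lebesgue measure. If $a$ has order $q$, put $H(a,\beta)=q\max(1,|\beta|)$. For measurable $g_1,\dots,g_n:\mathbb K\to[0,1]$ define
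$$\widehat g(a,\beta)=\int_{\mathbb K^n}\prod_ig_i(z_i)\;e\big(a\cdot F(z_{\rm f})+\beta\cdot F(z_\infty)\big)\,dm^n.$$
If each $b_i^{(N)}$ converges to $g_i$, then $S(a+\beta N^{-d})\to\widehat g(a,\beta)$.

For fixed $Q$ and large $N$, the map $(a,\beta)\mapsto a+\beta N^{-d}$ is a measure-preserving bijection between the sets $\{H\le Q\}$ in $\Xi$ and in $(\mathbb T^R,\mu)$. So Proposition 6 and bounded convergence give $\int_{Q<H\le Q'}|\widehat g|\ll Q^{-\eta}$ whenever the $g_i$ are limits of weights. Continuous functions are such limits, and approximation in $L^1(m)$ extends the bound to all measurable $g_i$ with values in $[0,1]$. Letting $Q'\to\infty$ gives
$$\int_{H>Q}|\widehat g|\ll Q^{-\eta},\tag{4.1}$$
uniformly in $g_1,\dots,g_n$.

When all $g_i$ equal $g$, put $\Lambda(g)=\int_\Xi\widehat g$. By orthogonality, Proposition 6 and (4.1), if $b^{(N)}$ converges to $g$ then
$$N^{Rd}\,\mathbb E_x\,1_{F(x)=0}\prod_ib^{(N)}(x_i)\longrightarrow\Lambda(g).\tag{4.2}$$

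For $L>0$ and $M\in\mathbb N$, consider the nonnegative kernel
$$k_{L,M}(y)=\prod_{j=1}^RL\Big(\frac{\sin\pi Ly_{j,\infty}}{\pi Ly_{j,\infty}}\Big)^2\cdot M\,1_{M\mid y_{j,\rm f}}.$$
Its Fourier expansion is
$$k_{L,M}(y)=\sum_{Ma=0}\int\prod_j\Big(1-\frac{|\beta_j|}L\Big)_+e(a\cdot y_{\rm f}+\beta\cdot y_\infty)\,d\beta.$$
By (4.1) and dominated convergence,
$$\Lambda(g)=\lim_{L,M}\int\prod_ig(z_i)\;k_{L,M}(F(z))\,dm^n,\tag{4.3}$$
where $L\to\infty$ and $M$ eventually becomes divisible by each positive integer.

### The local counting functional

Fix $W\ge2$, and put
$$G=\mathbb R_{>0}\times\prod_{p\le W}\mathbb Q_p^\times,\qquad\Omega=\{z\in G:|z_v|_v\le1\text{ for all }v\}.$$
Let $dz$ be additive Haar measure, normalised so that $\Omega$ has measure 1. Put $|t|=\prod_v|t_v|_v$, $d^\times t=dt/|t|$, and $\tau_th(z)=h(tz)$. Let $Z\subseteq G^n$ be the set of points that are nonsingular zeros of $F$ at $\infty$ and at every $p\le W$.

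For measurable $h:G\to[0,1]$ supported in some dilate $t\Omega$, define
$$\Lambda_W(h)=\lim\int_{G^n}\prod_ih(z_i)\;k_{L,M}(F(z))\,dz,\tag{4.4}$$
where $M=\prod_{p\le W}p^{e_p}$, and $L$ and all the $e_p$ tend to infinity.

**Lemma 7.** *The limit (4.4) exists and is monotone in $h$. Moreover:*

(i) $\Lambda_W(\tau_th)=|t|^{Rd-n}\Lambda_W(h)$.

(ii) *$\Lambda_W$ is weak-∗ continuous on the functions supported in a fixed dilate of $\Omega$.*

(iii) *For compact $C\subseteq G$, the function $\Phi(x)=\int_C\prod_ih(tx_i)\,d^\times t$ is continuous on $G^n$. If $\Phi(x)>0$ for some $x\in Z$, then $\Lambda_W(h)>0$.*

*Proof.* Suppose first that $h$ is supported in $\Omega$, and regard it as a function on $\mathbb K$ in the integer case. By (4.1), the limit exists. It equals the integral of $\widehat h$ over those $(a,\beta)$ for which the order of $a$ has no prime factor above $W$.

Each value $\widehat h(a,\beta)$ is weak-∗ continuous in $h$, because its continuous kernel is a uniform limit of sums of product functions. Bounded convergence and the uniform bound (4.1) now give (ii) for $\Omega$.

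Substitute $z\mapsto t^{-1}z$ in the integral (4.4) for $\tau_th$. The result is $|t|^{Rd-n}$ times the integral for $h$ with parameters
$$L'=Lt_\infty^{-d},\qquad e_p'=e_p+d\operatorname{ord}_p(t_p).$$
This proves existence in general, together with (i) and (ii). Monotonicity holds because the kernel is nonnegative.

The function $\Phi$ is continuous because translation is continuous in $L^1_{\rm loc}(G)$. The convergence of (4.4) for $\tau_th$ is uniform in $t\in C$, by the formulae for $L'$ and $e_p'$. Integrating over $t\in C$ gives
$$\Lambda_W(h)\int_C|t|^{Rd-n}d^\times t=\lim\int\Phi(z)\,k_{L,M}(F(z))\,dz.$$
If $x\in Z$ and $\Phi(x)>0$, then $\Phi$ is bounded below on a product neighbourhood of $x$. At each place, $F_1,\dots,F_R$ form part of a system of local coordinates at $x$. So the integral of $k_{L,M}(F(z))$ over this neighbourhood stays bounded away from zero. This proves (iii). ∎

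### Removing the large primes

**Lemma 8.** *Let $\delta>0$, and let $W$ be sufficiently large in terms of $\delta$ and $F$. Given measurable $g:\mathbb K\to[0,1]$, let $\bar g$ be its $m$-average over the coordinates $p>W$. Let $B=\{z\in\Omega:\bar g(z)\ge\delta\}$, where in the prime case we include only points with unit $p$-adic coordinates. Then*
$$\Lambda(g)\ge\tfrac12\delta^n\Lambda_W(1_B).$$

*Proof.* Suppose that $g_1,\dots,g_n$ depend only on the coordinates $p>W$. Then
$$\widehat g(a,\beta)=A(a)I(\beta),\qquad I(\beta)=\int_{[0,1]^n}e(\beta\cdot F),$$
where $A(0)=\prod_i\int g_i\,dm$. Since $\int_{|\beta|\le1}|I|\gg1$, the bound (4.1) shows that the sum of $|A(a)|$ over all $a$ of order greater than $W$ is $O(W^{-\eta})$.

In (4.3), write $M=M_1M_2$, where $M_1$ is composed of primes $p\le W$ and $M_2$ of primes $p>W$. Fix the coordinates of $z_1,\dots,z_n$ at $\infty$ and at $p\le W$. Integrate $\prod_ig(z_i)\,M_2^R1_{M_2\mid F(z_{\rm f})}$ over the other coordinates. By the preceding paragraph, applied to the $n$ fibres of $g$, the result is
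$$\sum_{M_2a=0}A(a)=\prod_i\bar g(z_i)+O(W^{-\eta}).$$
This quantity is always nonnegative. For large $W$ it is at least $\delta^n/2$ on $B^n$.

On $B$, the marginal of $m$ is $dz$ times a constant that is at least 1. Now multiply by $k_{L,M_1}(F(z))$, integrate over the remaining coordinates, and pass to the limit. ∎

## 5. Dense sets: proof of Theorem 2

Clearly (b) implies (a).

Assume (a). Taking $A=\{x\in\mathcal U_N:x\equiv1\bmod p^k\}$ gives nonsingular zeros tending to $\mathbf 1$ in $\mathbb Q_p^n$ as $k\to\infty$. Taking $A=\mathcal U_N\cap((1-\varepsilon)N,N]$ and dividing by $N$ does the same over $\mathbb R$. Thus (c) holds.

Assume (c), and suppose that (b) fails. By Lemma 5, there are $\delta>0$ and sets $A_N\subseteq\mathcal U_N$ of relative density at least $\delta$, along a sequence of $N$, such that $A_N^n$ contains $o(|\mathcal U_N|^nN^{-Rd})$ zeros in total. Pass to a subsequence on which $1_{A_N}$ converges to some $g$.

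We have $\int g\,dm\ge\delta$. In the prime case this uses the fact that $\log p\sim\log N$ for almost all primes $p\le N$. Each element of $\mathcal U_N$ has probability $O(1/|\mathcal U_N|)$, so (4.2) gives $\Lambda(g)=0$.

Apply Lemma 8 with $\delta/2$. The resulting set $B$ has positive measure, and $\Lambda_W(1_B)=0$. Choose a compact $C\subseteq G$ that meets $B$ in positive measure. For $h=1_B$, the continuous function $\Phi$ of Lemma 7 is positive at $\mathbf 1$. By (c), it is therefore positive at some point of $Z$. Lemma 7(iii) gives $\Lambda_W(1_B)>0$, a contradiction. ∎

## 6. Colourings: proof of Theorem 1

Clearly (b) implies (a).

### Necessity of the local conditions

Assume (a). We use variants of Rado's colourings.

Colour each positive integer by its class in the finite group $\mathbb Q_p^\times/(\mathbb Q_p^\times)^k$. Dividing a monochromatic nonsingular zero by its first coordinate gives (L$_p$).

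Next, cut $[0,1)$ into finitely many intervals of length less than $\varepsilon$. Colour $x$ by the pair of intervals containing the fractional parts of $\log_2x$ and $\log_3x$. The same division gives (L$_\infty$).

Thus (c) holds. This implication does not use (H).

### Zeros near geometric progressions

Let $G_\infty=\mathbb R_{>0}$ and $G_p=\mathbb Q_p^\times$. Let $Z_v$ be the set of nonsingular zeros of $F$ in $G_v^n$.

We use quantifier elimination, due to Tarski and Seidenberg over $\mathbb R$ and to Macintyre [Ma] over $\mathbb Q_p$, in the following form. Let $Y\subseteq\mathbb Q_v^s$ be first-order definable with parameters. Then there are an integer $k\ge1$ and finitely many nonzero polynomials $f$ over $\mathbb Q_v$ such that membership of $y$ in $Y$ depends only on the classes of the values $f(y)$ in $\{0\}\cup\mathbb Q_v^\times/(\mathbb Q_v^\times)^k$. Over $\mathbb R$ one takes $k=2$.

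**Lemma 9.** *Assume (L$_v$), and let $O$ be a neighbourhood of 1 in $G_v$. There is $\gamma\in G_v^n$ such that, for every integer $\ell\ge1$, some $x\in Z_v$ satisfies $x_i\in\gamma_i^\ell O$ for all $i$.*

*Proof.* Choose $x^{(j)}\in Z_v$ as in (L$_v$), with exponent $j!$ if $v=p$ and with $\varepsilon=1/j$ if $v=\infty$. After passing to a subsequence, we may assume that for every $a\in\mathbb Z^n$ the absolute value of the Laurent monomial $(x^{(j)})^a$ converges in $[0,\infty]$. Let $\Gamma$ be the set of $a$ for which the limit is neither 0 nor $\infty$. It is a subgroup, and $\mathbb Z^n/\Gamma$ is torsion-free.

For $a\in\Gamma$ we claim that $(x^{(j)})^a\to1$.

- If $v=p$, its valuation is bounded and divisible by $j!$, so it is eventually zero. The monomial is then the $j!$-th power of a unit, and tends to 1.
- If $v=\infty$, its limit is an integer power of both 2 and 3, so equals 1.

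Extend a basis of $\Gamma$ to a basis of $\mathbb Z^n$. The corresponding monomials define an automorphism $x\mapsto(u,y)$ of $G_v^n$, where $u$ comes from the basis of $\Gamma$. Then $u^{(j)}\to\mathbf 1$, while every nonconstant Laurent monomial in $y^{(j)}$ tends to 0 or $\infty$ in absolute value. If there are no $y$ coordinates, take $\gamma=\mathbf 1$.

Otherwise, fix $\epsilon>0$ so small that the point with coordinates $(u,\mathbf 1)$ lies in $O^n$ whenever $|u-\mathbf 1|_v<\epsilon$. In the new coordinates, put
$$Y=\{y:(u,y)\in Z_v\text{ for some }u\text{ with }|u-\mathbf 1|_v<\epsilon\}.$$
This set is definable and contains $y^{(j)}$ for large $j$. Take the integer $k$ and the polynomials given by quantifier elimination.

Each of these polynomials $f=\sum c_ay^a$ has a dominant term along our sequence. That is, there is $a_0$ with $c_{a_0}\ne0$ such that $(y^{(j)})^{a-a_0}\to0$ for every other exponent $a$ occurring in $f$.

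Fix $y=y^{(j)}$ with $j$ large. Then $y\in Y$, its coordinates are $k$-th powers, and all the numbers $|y^{a-a_0}|_v$ are as small as we wish. Replacing $y$ by its coordinatewise power $y^\ell$, with $\ell\ge1$, does not increase these numbers. Hence
$$\frac{f(y^\ell)}{c_{a_0}y^{\ell a_0}}$$
is close enough to 1 to be a $k$-th power, for every $\ell\ge1$.

So $f(y^\ell)$ has the same class as $c_{a_0}$, independently of $\ell$. Since $y\in Y$, it follows that $y^\ell\in Y$ for all $\ell\ge1$. Take $\gamma$ to be the point with coordinates $(\mathbf 1,y)$. ∎

### Sufficiency of the local conditions

Assume (c), and suppose that (b) fails. By Lemma 5, there are $r$-colourings of $[N]$, along a sequence of $N$, with $o(N^{n-Rd})$ monochromatic zeros in total. Pass to a subsequence on which the indicators of the colour classes converge to functions $g_1,\dots,g_r$. Then $\sum_cg_c=1$, and $\Lambda(g_c)=0$ for every $c$ by (4.2).

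Apply Lemma 8 with $\delta=1/r$. This fixes $W$ and gives sets $B_1,\dots,B_r$ that cover $\Omega$ up to a null set and satisfy $\Lambda_W(1_{B_c})=0$. By monotonicity we may shrink them to be disjoint.

**A compact dynamical system.** Let $\mathcal X$ be the set of tuples $h=(h_1,\dots,h_r)\in L^\infty(G)^r$ such that
$$h_c\ge0,\qquad\sum_ch_c=1,\qquad\Lambda_W(h_c1_{t\Omega})=0\quad\text{for all }c\text{ and all }t\in G.$$
By Lemma 7(i) and (ii), $\mathcal X$ is invariant under every $\tau_t$ and is weak-∗ compact. The action of $G$ on $\mathcal X$ is jointly continuous, because translation is norm continuous on $L^1(G)$.

The set $\mathcal X$ is nonempty. To see this, let $t_j=(1/j,(p^j)_{p\le W})$. The sets $t_j^{-1}\Omega$ increase to $G$. By Lemma 7, any weak-∗ limit point of the tuples $(\tau_{t_j}1_{B_c})_c$ lies in $\mathcal X$.

Choose a minimal nonempty closed invariant subset $\mathcal Y\subseteq\mathcal X$.

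**A weakly open set that is small in norm.** Fix a compact $C\subseteq G$ with $\int_Cd^\times t=1$, and put
$$\langle h,h'\rangle=\sum_c\int_Ch_ch'_c\,d^\times t,\qquad\|h\|_2^2=\langle h,h\rangle.$$
Choose $\epsilon>0$ with $rn\sqrt{2\epsilon}<r^{1-n}$. Let $E=\sup_{h\in\mathcal Y}\|h\|_2^2$, and pick $h^\circ\in\mathcal Y$ with $\|h^\circ\|_2^2>E-\epsilon$. The set
$$U=\{h\in\mathcal Y:\langle h,h^\circ\rangle>E-\epsilon\}$$
is an open neighbourhood of $h^\circ$ in $\mathcal Y$. Every $h\in U$ satisfies
$$\|h-h^\circ\|_2^2\le2E-2(E-\epsilon)=2\epsilon.\tag{6.1}$$

**Recurrence along a zero of $F$.** By joint continuity, there are a nonempty open $U'\subseteq\mathcal Y$ and a product neighbourhood $O$ of 1 in $G$ such that $\tau_tU'\subseteq U$ for all $t\in O$.

Apply Lemma 9 at each of the finitely many places of $G$. This gives $\gamma_1,\dots,\gamma_n\in G$ such that, for every $\ell\ge1$, some $x\in Z$ has $x_i\in\gamma_i^\ell O$ for all $i$.

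We now use the standard multiple recurrence argument (compare [FW]). By minimality, finitely many sets $\tau_{s_j}^{-1}U'$, with $s_j\in G$, cover $\mathcal Y$. Colour $a\in\mathbb Z^n$ by an index $j$ such that
$$\tau_{s_j\gamma^a}h^\circ\in U',\qquad\text{where }\gamma^a=\prod_i\gamma_i^{a_i}.$$
Gallai's theorem [GRS] states that every finite colouring of $\mathbb Z^n$ contains a monochromatic translate of a positive integer dilate of any given finite set. Apply it to the standard basis $\mathbf e_1,\dots,\mathbf e_n$. We obtain $a\in\mathbb Z^n$ and $\ell\ge1$ such that all the points $a+\ell\mathbf e_i$ have the same colour $j$.

Put $h=\tau_{s_j\gamma^a}h^\circ\in\mathcal Y$. Then $\tau_{\gamma_i^\ell}h\in U'$ for all $i$. Choose $x\in Z$ with $x_i\in\gamma_i^\ell O$ for all $i$. It follows that
$$\tau_{x_i}h\in U\qquad(1\le i\le n).$$

**The contradiction.** By telescoping the product, and then using (6.1) and convexity,
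$$\sum_c\int_C\prod_ih_c(tx_i)\,d^\times t\ge\int_C\sum_c(h_c^\circ)^n\,d^\times t-rn\sqrt{2\epsilon}\ge r^{1-n}-rn\sqrt{2\epsilon}>0.$$
Choose a dilate $t_0\Omega$ containing all the compact sets $x_iC$. Lemma 7(iii) now gives $\Lambda_W(h_c1_{t_0\Omega})>0$ for some $c$. This contradicts $h\in\mathcal X$, and Theorem 1 is proved. ∎

## 7. Explicit criteria

**Lemma 10.** *Let $F$ be a single integral form.*

(i) *If (L$_p$) holds for all $p$, then $F(\mathbf 1_I)=0$ for some nonempty $I$.*

(ii) *If $F(\mathbf 1_I)=0$ and $\partial_iF(\mathbf 1_I)\ne0$ for some $i\in I$, then (L$_v$) holds for all $v$.*

*Proof.* (i) Take a prime $p>\max_I|F(\mathbf 1_I)|$, and apply (L$_p$) with $k=p-1$. Divide the zero by a coordinate of largest absolute value. Its coordinates are then $(p-1)$-th powers in $\mathbb Z_p$, and one of them is 1. So the zero is congruent modulo $p$ to some $\mathbf 1_I$ with $I\ne\emptyset$. Hence $p\mid F(\mathbf 1_I)$, which forces $F(\mathbf 1_I)=0$.

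(ii) Put $x_j=s$ for $j\notin I$ and $x_j=1$ for $j\in I\setminus\{i\}$. For small $s$, the implicit function theorem gives a nonsingular zero with $x_i\to1$ as $s\to0$.

Over $\mathbb Q_p$, take $s=p^{k\ell}$ with $\ell$ large, and note that elements close to 1 are $k$-th powers. Over $\mathbb R$, take $s=2^{-\ell}$, where $\ell\to\infty$ along a sequence with $\|\ell\log_32\|\to0$. ∎

**Proof of Corollary 3.** Every nonzero zero of $F$ is nonsingular.

If $F$ is non-diagonal, part (i) follows from Theorem 1. If $F$ is diagonal, the conditions (L$_v$) are still necessary by §6. By Lemma 10(i), they imply that a nonempty set of coefficients sums to zero. This is sufficient for large $n$ by [CLP, Theorem 1.3].

Under the hypothesis of (ii), every zero $\mathbf 1_I$ with $I\ne\emptyset$ has $\partial_iF(\mathbf 1_I)\ne0$ for some $i\in I$. So (ii) follows from (i) and Lemma 10.

For (iii), if $F(\mathbf 1)=0$ then condition (c) of Theorem 2 holds. If $F(\mathbf 1)\ne0$, choose a prime $p>|F(\mathbf 1)|$. There is then no solution with all coordinates congruent to 1 modulo $p$. ∎

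**Example: the subset-sum condition is not sufficient.** For $n\ge1024$ and $a\in\{1,2\}$, let
$$F_a=x_1x_3-a(x_1-x_2)^2+\sum_{j=4}^n(-25)^jx_j^2.$$
Both quadratic forms are nonsingular, have zeros in positive integers, and vanish at $\mathbf 1_{\{1,2\}}$. We claim that $F_1=0$ is partition regular and that $F_2=0$ is not.

For $F_1$, let $c=\sum_{j=4}^n(-25)^j$, and take
$$x_1=1,\qquad x_2=1+s\sqrt{1+cs^2},\qquad x_3=\dots=x_n=s^2.$$
Choosing $s$ as in the proof of Lemma 10(ii) verifies every (L$_v$). Theorem 1 therefore applies.

For $F_2$, suppose that the coordinates of a zero are nonzero $4n$-th powers in $\mathbb Q_5$. Since $-1$ is a square in $\mathbb Q_5$, the terms $x_1x_3$ and $(-25)^jx_j^2$ are all nonzero squares. Their valuations are congruent to $0$ and $2j$ modulo $4n$, so they are distinct. Their sum is therefore a nonzero square times an element of $1+5\mathbb Z_5$, and so is itself a nonzero square. But this sum equals $2(x_1-x_2)^2$, and 2 is not a square in $\mathbb Q_5$. Thus (L$_5$) fails.

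## References

- [BLM] J. M. Barrett, M. Lupini, J. Moreira, *On Rado conditions for nonlinear Diophantine equations*, European J. Combin. 94 (2021), 103277.
- [Bi] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. Ser. A 265 (1962), 245–263.
- [BP] T. D. Browning, S. Prendiville, *A transference approach to a Roth-type theorem in the squares*, arXiv:1510.00136.
- [Cha] J. Chapman, *Partition regularity for systems of diagonal equations*, arXiv:2003.10977.
- [CC] J. Chapman, S. Chow, *Generalised Rado and Roth criteria*, Ann. Sc. Norm. Super. Pisa 26 (2025), 1263–1312.
- [Ch] S. Chow, *Roth–Waring–Goldbach*, Int. Math. Res. Not. (2018).
- [CLP] S. Chow, S. Lindqvist, S. Prendiville, *Rado's criterion over squares and higher powers*, J. Eur. Math. Soc. 23 (2021), 1925–1997.
- [CPV] S. Chow, S. Prendiville, S. Vazquez, *Arithmetic regularity as an alternative to transference*, arXiv:2606.02312.
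- [CM] B. Cook, Á. Magyar, *Diophantine equations in the primes*, Invent. Math. 198 (2014), 701–737.
- [Da] H. Davenport, *Analytic Methods for Diophantine Equations and Diophantine Inequalities*, 2nd ed., Cambridge, 2005.
- [DY] Y. Diao, S. Yamagishi, *Prime points on smooth hypersurfaces*, arXiv:2610.09735.
- [Di] R. Dietmann, *Weyl's inequality and systems of forms*, Q. J. Math. 66 (2015), 97–110.
- [DL] M. Di Nasso, L. Luperi Baglini, *Ramsey properties of nonlinear Diophantine equations*, arXiv:1606.02056.
- [FW] H. Furstenberg, B. Weiss, *Topological dynamics and combinatorial number theory*, J. Analyse Math. 34 (1978), 61–85.
- [GRS] R. Graham, B. Rothschild, J. Spencer, *Ramsey Theory*, 2nd ed., Wiley, 1990.
- [G1] B. Green, *Roth's theorem in the primes*, Ann. of Math. 161 (2005), 1609–1636.
- [G2] B. Green, *Quadratic forms in 8 prime variables*, Geom. Funct. Anal.
- [Ke] E. Keil, *Translation invariant quadratic forms in dense sets*, arXiv:1308.6680.
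- [LZ] J. Liu, L. Zhao, *On forms in prime variables*, arXiv:2105.12956.
- [Ma] A. Macintyre, *On definable subsets of $p$-adic fields*, J. Symbolic Logic 41 (1976), 605–610.
- [PTZZ] Z. Pei, M. Tan, W. Zhang, L. Zhao, *Translation invariant quadratic forms in 8 variables and dense sets of primes*, arXiv:2610.01091.
- [Ra] R. Rado, *Studien zur Kombinatorik*, Math. Z. 36 (1933).
- [Ro] K. F. Roth, *On certain sets of integers* I, II, J. London Math. Soc. 28 (1953) and 29 (1954).
- [Sc] D. Schindler, *A variant of Weyl's inequality for systems of forms and applications*, in *Advances in the Theory of Numbers*, Fields Inst. Commun. 77 (2015), 207–218.
- [Y] S. Yamagishi, *Diophantine equations in primes: density of prime points on affine hypersurfaces*, Duke Math. J. 171 (2022).
- [Zh] L. Zhao, *Translation invariant quadratic forms and dense sets of primes*, arXiv:2105.12958.
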